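\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\def\limo{\lim_{\omega}}
\def\e{\epsilon}
\def\bE{{\mathbb E}}
\def\bP{{\mathbb P}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cZ{{\mathcal Z}}
\def\mk{{\mathfrak m}}
\def\Sym{{\rm Sym}}
\def\tr{{\rm tr}}
\def\ti{t_{\rm inj}}

\begin{document}

\title{Limits of Hypergraphs of Unbounded Uniformity\\ and a Uniform Removal Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the limit theorem of Elek and Szegedy to sequences of $k$-uniform hypergraphs in which $k$ tends to infinity. We construct the limit objects and determine exactly which Venn diagrams have a well-defined limit density. For these diagrams we also prove a removal lemma whose constants do not depend on $k$.
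\end{abstract}

\tableofcontents

\section{Introduction}

The hypergraph limit theorem of Elek and Szegedy \cite{ES1,ES2} assigns to a sequence of $k$-uniform hypergraphs $H_i$ and a nonprincipal ultrafilter $\omega$ a function $W$ of $2^k-1$ variables such that $\limo t(K,H_i)=t(K,W)$ for all $K$. It extends the graph case of Lov\'asz and Szegedy \cite{LS}, and it is closely related to the Aldous--Hoover representation of exchangeable arrays (see Austin \cite{Au}). Zhao \cite{Zh} derived it from weak regularity, and Coregliano and Razborov \cite{CR} treated arbitrary finite relational languages. In all these versions $k$ is fixed, and the domain of $W$ depends on $k$. They provide no limit for families of $k$-sets with growing $k$, which are common in extremal set theory.

In this paper we remove the assumption that $k$ is fixed. Let $H_i$ be $k_i$-uniform, where $k_i\to\infty$. We test $H_i$ with $k_i$-uniform hypergraphs $K_i$ that have a fixed number $m$ of edges and whose Venn diagrams, scaled by $1/k_i$, converge to a {\it pattern} $K$. The pattern is {\it primitive} if the incidence vectors of its cells generate $\bZ^m$. This condition is open and dense. It holds, for instance, if every edge has a private part.

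Our Main Theorem (Theorem \ref{main}) gives a measurable function $W$ on one explicit probability space such that
$$\limo t(K_i,H_i)=t(K,W)\qquad\mbox{for every primitive pattern }K.$$
Nothing further is assumed about the $H_i$. The same holds for injective densities if $k_i=o(|V(H_i)|)$. The result is sharp in two ways (Theorem \ref{sharp}). Every measurable $W$ with values in $[0,1]$ occurs as a limit. For every pattern that is not primitive, the left side can depend on the choice of the $K_i$, so no limit object of any kind computes it from $K$.

The variables of $W$ come from a hierarchy of Poisson processes and white noises, which we call the cascade. Some examples show why. If half of the vertices are red, the excess of red vertices in a random $k$-set is a Gaussian variable. Its excess of edges in a fixed random graph is another one, of order two. A graph of density about $k^{-2}$ contributes a Poisson number of pairs. These pairs may have links of any of these kinds, and finite sets of them may carry ordinary hypergraphons.

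The Poisson variables of the limit can be traced back to bounded sets of vertices of the $H_i$. We use this to prove a Removal Lemma for primitive hypergraphs with constants independent of $k$ (Theorem \ref{removal}). It follows that their Tur\'an densities converge as $k\to\infty$. The closest results we know are the removal lemmas of Friedgut and Regev \cite{FR} for two disjoint edges, and of Lifshitz \cite{Li} for hypergraphs whose edges have bounded intersections. Here the intersections have size proportional to $k$.

The plan of the proof follows \cite{ES1}: we take an ultraproduct, obtain conditional independence from Fubini's theorem, pass to a separable realization, and deduce removal from the Lebesgue density theorem. Nested Poisson processes and white noises of higher order occur in Kallenberg's representations of exchangeable random measures in the plane and of exchangeable random sheets \cite{Ka2}. Gaussian variables of higher order also underlie the description of limits of polynomials by Herry, Malicet and Poly \cite{HMP}. The notions of stability and sensitivity are those of Benjamini, Kalai and Schramm \cite{BKS}. Our counting lemma is deduced from the inverse theorem of Bhangale, Khot, Liu and Minzer \cite{BKLM}; for connected distributions a result of this kind is in \cite{BrKLM}. The results that we quote are collected in the Appendix.

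One question is left open. For an imprimitive pattern one could allow only those $K_i$ that have exactly the same cells as $K$. We do not describe the limits of these densities.

\section{Analysis on the ultraproduct of Poisson spaces}

\subsection{The cascade}

Let $T=[0,\infty)$, with Lebesgue measure $|\cdot|$. We regard its points as binary expansions. This doubles countably many points and makes the dyadic intervals compact and open. An {\bf elementary set} is a nonempty finite union of dyadic intervals. An {\bf exchange} is a map of $T$ that permutes finitely many dyadic intervals of equal length by translations. A {\bf box} is a product $B_1\times\dots\times B_s$ of disjoint dyadic intervals of equal length, and its {\bf support} is $B_1\cup\dots\cup B_s$. Our measures on $T^s$ are carried by the tuples with distinct coordinates. A nonnegative additive function on boxes extends uniquely to such a measure.

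We construct a random countable set of {\bf nodes}. A node $(S,d,x)$ has a finite set $S$ of nodes as its {\bf ancestors}, a {\bf label} $x\ge0$, and a position in $T^d$, whose coordinates are its {\bf sites}. A finite set $S$ of nodes is {\bf closed} if it contains the ancestors of its members. Its {\bf weight} $\|S\|$ is its total number of sites. At the start only the empty set is closed.

\begin{definition}
The {\bf cascade} $\gamma$ is built by the following steps, for $s=1,2,\dots$, with independent random choices.

{\rm Step $2s-1$.} For each closed set $S$ with $d=s-\|S\|>0$, take a Poisson process $\Pi_{S,d}$ on $T^d\times[0,\infty)$ with Lebesgue intensity. Each of its points $(t,x)$ creates a node $(S,d,x)$ of {\bf level} $s$ at position $t$. Then give each closed set $S$ of weight $s$ a uniform variable $U_S\in[0,1]$.

{\rm Step $2s$.} For the same pairs $(S,d)$, take Gaussian white noises $G_{S,d,l}$, $l\geq1$, on $T^d$.
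\end{definition}

We write $\gamma_r$ for the result of the first $r$ steps. The {\bf skeleton} $\zeta$ is $\gamma$ without the white noises. Almost surely all sites are distinct, and so are all labels. For a closed set $S$, let $\tau(S)\in T^{\|S\|}$ list its sites, the nodes being ordered by their labels.

A node is {\bf visible} in $A\subseteq T$ if its sites and those of its ancestors lie in $A$. The restriction $\gamma|A$ consists of the visible nodes and, for the closed sets $S$ of such nodes, of the $U_S$ and the restrictions of the $G_{S,d,l}$ to $A^d$. Restrictions to disjoint sets are independent. Measure preserving bijections act on cascades by moving sites and white noises, and they preserve the law.

Let $0<|A|<\infty$. For each $(S,d)$, number the visible nodes $(S,d,x)$ by increasing label. This indexes the nodes and closed sets of $\gamma|A$ by fixed countable sets. With this indexing, the label sequences, the sites, the $U_S$ and the white noises are all independent. The {\bf $L$-window} over $A$ consists of the visible nodes of level at most $L$ whose labels and ancestors' labels are less than $L$, together with the $U_S$ for the closed sets of these nodes. It is almost surely finite.

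\begin{definition}
If $|A|=1$, the {\bf shadow} $\gamma[A]$ consists of the labels and the variables $U_S$ of $\gamma|A$, and of the standard normal variables $G_{S,d,l}(A^d)$, all indexed as above. Its law does not depend on $A$. We denote the resulting product probability space by $\Omega$. The shadow without its normal variables is denoted by $\zeta[A]$.
\end{definition}

\begin{lemma}\label{shadow}
{\rm (i)} If $W\in L^2(\Omega)$, then $\|W(\gamma[A])-W(\gamma[A'])\|_2\to0$ as $|A\triangle A'|\to0$.

{\rm (ii)} Let $I=[0,1)$. A bounded function of $\gamma|I$ that is invariant under the exchanges of $I$ is almost surely a function of $\gamma[I]$.
\end{lemma}

\begin{proof}
(i) We may take $A=[0,1)$ and $A'=[\delta,1+\delta)$. For each $L$, with probability tending to $1$, no node of the $L$-window over $[0,2)$ has a site in $A\triangle A'$. So each coordinate of $\gamma[A']$ tends in probability to that of $\gamma[A]$. This proves the claim for bounded continuous functions of finitely many coordinates, and these are dense.

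(ii) Let $Z$ be invariant, with $\bE(Z\mid\gamma[I])=0$. Let $Z_N$ be its conditional expectation given $\gamma[I]$, the first $N$ digits of all sites, and the white noises on products of dyadic intervals of length $2^{-N}$. Then $Z_N\to Z$ in $L^2$. Let $g_N$ be the exchange that swaps the first $N$ digits with the next $N$. On $I^d$, functions of mean zero that depend on these two groups of digits are orthogonal. Hence $Z_N$ and $Z_N\circ g_N$ are conditionally independent given $\gamma[I]$, and $\bE Z^2=\lim\bE(Z_N\cdot Z_N\circ g_N)=0$.
\end{proof}

\subsection{Equivariant Random Measures}

Consider a random set function on $T^s$ that is a function of $\gamma_r$. It is {\bf local} if its restriction to $A^s$ is almost surely a function of $\gamma_r|A$, for every elementary $A$. It is {\bf equivariant} if applying an exchange to $\gamma_r$ almost surely moves it by that exchange.

The {\bf mark} $\mk(S)$ of a closed set of $\gamma_r$ consists of its nodes without their positions, and of those $U_R$, $R\subseteq S$, that belong to $\gamma_r$. If $\|S\|\le s$, let $\lambda_S$ be the Lebesgue measure on $\{\tau(S)\}\times T^{s-\|S\|}$. It is a point mass if $\|S\|=s$. The group $\Sym(s)$ acts on $T^s$ by permuting coordinates.

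\begin{lemma}[Rigidity]\label{rigid}
Let $\Psi$ be a random signed measure on $T^s$ that is a local equivariant function of $\gamma_r$. Suppose that $\bE|\Psi|$ is finite on bounded sets. Then almost surely $\Psi$ is a countable linear combination of the measures $\pi\lambda_S$, where $\pi\in\Sym(s)$ and $S$ is a closed set of $\gamma_r$ with $\|S\|\le s$. The coefficient of $\pi\lambda_S$ is a Borel function of $\pi$ and $\mk(S)$.
\end{lemma}

\begin{proof}
We may assume that $\Psi\ge0$, and we write $\gamma$ for $\gamma_r$. Fix an elementary set $A$ and $j\le s$. Consider the finite measure $\bP(d\gamma)\Psi(dt)$ on pairs $(\gamma|A,t)$ with $t\in A^s$. Let $C$ be its restriction to the event that $t_j$ is not a site of $\gamma|A$. It is invariant under the exchanges of $A$.

Cut $A$ into dyadic intervals of length $2^{-N}$. Apply to the pair the transposition of the interval containing $t_j$ with a uniformly random interval. This preserves $C$, because the transposition of $I$ and $I'$ maps the part of $C$ where $t_j\in I$ onto the part where $t_j\in I'$.

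Now let $N\to\infty$. The labels and the $U_S$ do not change. A given site, or a coordinate of $t$ other than $t_j$, moves only on a set of measure tending to zero. The value of a given white noise on a given product of dyadic intervals changes by at most the largest modulus of $O(4^N)$ centered normal variables of variance $O(2^{-N})$. This tends to zero almost surely. Testing with bounded continuous functions of finitely many of these quantities, we see that $C$ is preserved if $t_j$ is replaced by an independent uniform point of $A$ and nothing else is changed.

This holds for each $j$. So on $A^s$ the measure $\Psi$ is a countable combination of Lebesgue measures on flats, a flat being obtained by fixing some coordinates at sites of $\gamma|A$. These measures are mutually singular, so the expansions for different $A$ are consistent. If a flat has a nonzero coefficient, its fixed coordinates are therefore sites of $\gamma|A$ for every elementary $A$ that contains them. Shrinking $A$ shows that they are exactly the sites of a closed set.

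It remains to study the coefficient $c$ of $\pi\lambda_S$. By repeated use of the Mecke formula, summation over the closed sets of a given weight satisfies
$$\bE\sum_S F(\gamma,S)=\int\!\!\int \bE F(\gamma^{\mk,t},S)\,dt\,\rho(d\mk).$$
Here $\rho$ is $\sigma$-finite, and $\gamma^{\mk,t}$ is the cascade in which a closed set $S$ with mark $\mk$ is planted at $t$ and everything else is generated as before. For almost all $(\mk,t)$, locality shows that $c$ is a function of $\gamma^{\mk,t}|A$ for every elementary $A$ containing the coordinates of $t$.

Fix one such set $A_0$, and a bounded continuous function $F$ of finitely many coordinates of $\gamma^{\mk,t}|A_0$. Let $A\subseteq A_0$ be another such set. For each closed $R\subseteq S$ and each $d$, delete the unplanted points of $\Pi_{R,d}$ lying over $A^d$, with their descendants, and set the $G_{R,d,l}$ to zero on $A^d$. What remains is independent of $\gamma^{\mk,t}|A$. As $|A|\to0$, the effect of this change on $F$ tends to zero in probability. So $F$ is uncorrelated with every bounded function of $c$, and $c$ is almost surely a constant $\psi(\mk,t)$.

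By equivariance, $\psi(\mk,\cdot)$ is invariant under exchanges. These act transitively on the boxes of each size, so $\psi(\mk,\cdot)$ is constant almost everywhere.
\end{proof}

\subsection{Kernels, Rare Sets and Conditional Independence}

Fix a nonprincipal ultrafilter $\omega$, finite sets $X_i$ with ultraproduct ${\bf X}$, and positive numbers $p_i\to0$. For each $i$, let $(P_x)_{x\in X_i}$ be independent Poisson processes of rate $p_i$ on $T$. Put $\xi_x(I)=P_x(I)-p_i|I|$. We work on the ultraproduct of these probability spaces, with its Loeb measure.

Let $X_i^{(s)}$ be the set of $s$-tuples with distinct entries. A {\bf kernel} of order $s$ is a sequence $v$ of functions $v_i:X_i^{(s)}\to\bR$ with $\|v\|^2=\limo p_i^s\sum_zv_i(z)^2<\infty$. A {\bf rare set} $R$ is a sequence of sets $R_i\subseteq X_i^{(s)}$ whose indicators form a kernel. We identify it with its ultraproduct. For a box $B$ we define the {\bf statistics}
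$$\eta_R(B)=\limo\sum_{z\in R_i}\prod_{j=1}^sP_{z_j}(B_j),\qquad
M_v(B)=\limo\sum_zv_i(z)\prod_{j=1}^s\xi_{z_j}(B_j),$$
and extend them additively to finite unions of boxes. We have
\begin{equation}\label{moments}
\bE\eta_R(B)\le\|1_R\|^2|B|,\qquad \bE M_v(B)^2\le\|v\|^2|B|.
\end{equation}
The joint law of the statistics is invariant under exchanges.

We give $\eta_R$ the {\bf rank} $2s-1$ and $M_v$ the rank $2s$. Let $\cA_r$ be the complete $\sigma$-algebra generated by all statistics of rank at most $r$. Define $\cA_r(A)$ in the same way, using only boxes with support in $A$.

\begin{lemma}\label{indep}
{\rm (i)} Let $A$ be elementary. If $Z$ is integrable and depends only on the Poisson points in $A$, then $\bE(Z\mid\cA_r)=\bE(Z\mid\cA_r(A))$.

{\rm (ii)} Let $B^1,\dots,B^q$ be boxes of the same size with distinct supports. The families of statistics of rank $r$ on these boxes are conditionally independent given $\cA_{r-1}$.
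\end{lemma}

\begin{proof}
Fix the Poisson points outside $A$. Let $B$ be a box each of whose sides lies in $A$ or misses $A$, and let $B'$ be the product of its $s'$ sides in $A$. Summing over the other coordinates turns $M_v(B)$ into $M_{v'}(B')$. The expectation of $p_i^{s'}\sum v_i'^2$ has a finite ultralimit, so $v'$ is almost surely a kernel.

In the same way, $\eta_R(B)$ becomes a count of $s'$-tuples with integer weights $c_i\ge0$, where $\limo p_i^{s'}\sum c_i<\infty$ almost surely. The sets $R^l=\{c_i\ge l\}$ are rare, and the probability that $\eta_{R^l}(B')>0$ is $O(1/l)$. So this count equals $\sum_{l\ge1}\eta_{R^l}(B')$ almost surely. Thus a section of a statistic is a function of statistics of the same kind and of order $s'$. It is constant if $s'=0$.

(i) Let $F$ be a bounded function of finitely many generators of $\cA_r$. After subdividing the boxes, we see that almost all sections of $F$ are $\cA_r(A)$-measurable. By Fubini's theorem, $F$ is orthogonal to $Z-\bE(Z\mid\cA_r(A))$.

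(ii) Let $2^{-N}$ be the side length and let $A$ be the support of $B^1$. Let $\cC_N$ and $\cC_N(A)$ be defined like $\cA_{r-1}$ and $\cA_{r-1}(A)$, using only boxes of side $2^{-N}$. Each of $B^2,\dots,B^q$ has a side that misses $A$. So the sections of their statistics are $\cC_N(A)$-measurable, as are the sections of the generators of $\cC_N$.

Let $Z$ be a bounded function of the statistics of rank $r$ on $B^1$. As in (i), its conditional expectation given $\cC_N$ and the statistics on $B^2,\dots,B^q$ is $\bE(Z\mid\cC_N(A))$. This proves conditional independence given $\cC_N$. Subdividing the boxes produces boxes with distinct supports, so the same holds given $\cC_{N'}$ for all $N'\ge N$. These $\sigma$-algebras increase to $\cA_{r-1}$, and martingale convergence finishes the proof.
\end{proof}

\begin{lemma}\label{normal}
Let $v$ be a kernel of order $s$. Given $\cA_{2s-1}$, each $M_v(B)$ is normal, and the conditional variances form a measure without atoms.
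\end{lemma}

\begin{proof}
Cut a box $B^0$ into $\e^{-s}$ equal boxes $B$, where $\e=2^{-N}$. We first work with a fixed $i$. We have
$$\xi_x(B_j)=\sum_a\chi_a+\e\,\xi_x(B^0_j),$$
where $a$ runs over the points of $P_x$ in $B_j^0$ and $\chi_a=1_{a\in B_j}-\e$. Expand the sum defining $M_v(B)$ accordingly. The terms with a factor $\e\xi_x(B^0_j)$ have second moment $O(\e^{s+1})$. So their maximum over $B$ tends to zero in probability as $\e\to0$.

The remaining term is $\sum_ac_a\chi_{a_1}\cdots\chi_{a_s}$. Here $a$ runs over the tuples of Poisson points in $B^0$, and $c_a$ is the value of $v_i$ on their vertices, or zero if these are not distinct. The expectation of $\|c\|^2=\sum c_a^2$ is bounded. Condition on the numbers $P_x(B^0_j)$. Then the $c_a$ are fixed and the positions are independent and uniform.

Let $b_B$ be the sum of those $c_a$ for which $|c_a|>\sqrt\e$ and $a\in B$. It differs from the total contribution of the coefficients with $|c_a|>\sqrt\e$ by at most $s\sqrt\e\,\|c\|^2$. Let $Z_B$ be the contribution of the other coefficients. In a nonzero term of $\bE Z_B^4$, the four indices in each coordinate are either all equal or form two pairs. These cases give factors at most $\e$ and $\e^2$. For each choice of pairings, Cauchy--Schwarz bounds the sum of the moduli of the products of coefficients by $\|c\|^4$. Hence
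$$\sum_B\bE Z_B^4\le\sum_{|c_a|\le\sqrt\e}c_a^4+O(\e\|c\|^4)=O\big(\e\|c\|^2+\e\|c\|^4\big).$$
These estimates are uniform over a set of indices in $\omega$. So in the ultraproduct, $\max_B|M_v(B)-b_B|\to0$ in probability.

The variable $b_B$ is determined by the statistics of the rare sets $\{|v|>\sqrt\e,\ v>u\}$, $u$ rational. So it is $\cA_{2s-1}$-measurable. Along a subsequence, the maximum almost surely tends to zero in conditional probability. By Lemma \ref{indep}(ii) and the criterion for normality in the Appendix, $M_v(B^0)$ is conditionally normal. The same applies to each $M_v(B)$, so the largest of their conditional variances tends to zero. The variances are additive by Lemma \ref{indep}(ii).
\end{proof}

\subsection{Separable Realization and Lifting}

Let $\cD$ be a countable family of kernels and rare sets, closed under permutation of coordinates. Let $\Phi_r$ be the collection of its statistics of rank $r$.

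The {\bf type} of a tuple $z\in{\bf X}^s$ is the set of rare sets of $\cD$ that contain $z$. The possible types form a compact space $\cZ_s$ on which $\Sym(s)$ acts. In a bounded part of $T$, each rare set contains only finitely many tuples of Poisson points. Almost surely the points occurring in these tuples have distinct positions, since the positions are independent and uniform given the numbers of points. They also have distinct vertices, since $p_i\to0$. So $\Phi_{2s-1}$ is the same thing as a symmetric marked point process on $T^s$, with marks in $\cZ_s\setminus\{\emptyset\}$. It records the positions and types of these tuples.

\begin{theorem}[Separable Realization]\label{real}
Every countable family of kernels and rare sets is contained in a family $\cD$ with the following property. There are local equivariant functions $\widehat\Phi_r$ of $\gamma_r$ such that $(\widehat\Phi_r)_{r\ge1}$ has the same law as $(\Phi_r)_{r\ge1}$.
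\end{theorem}

\begin{proof}
For each $r$ and each elementary $A$, take a countable dense set of integrable functions $Z$ of the given statistics of rank at most $r$ in $A$. By Lemma \ref{indep}(i), $\bE(Z\mid\cA_{r-1})$ is a function of countably many statistics of rank less than $r$ in $A$. Add their kernels and rare sets to the family, close it under permutations, and repeat this infinitely often. Let $\cD$ be the union. Then the conditional law of $\Phi_r$ given $\cA_{r-1}$ is a function of $\Phi_1,\dots,\Phi_{r-1}$. Its marginal over $A$ depends only on their restrictions to $A$.

Suppose that $\widehat\Phi_1,\dots,\widehat\Phi_{r-1}$ have been constructed. Substituting them in this function gives a random law $\cL$. It is a local function of $\gamma_{r-1}$. It is equivariant because the joint law of the statistics is invariant. We shall construct a local equivariant $\widehat\Phi_r$ such that
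\begin{equation}\label{markov}
\mbox{the conditional law of $\widehat\Phi_r$ given $\gamma_{r-1}$ is $\cL$.}
\end{equation}
Below, $S$ runs over the closed sets of $\gamma_{r-1}$ with $d=s-\|S\|\ge0$.

{\it The case $r=2s-1$.} By Lemma \ref{indep}(ii), $\cL$ is the law of a symmetric marked point process with independent increments on $\{t_1<\dots<t_s\}$. So it is determined by its intensity measure $\Lambda$ (see the Appendix). Apply Lemma \ref{rigid} to $\Lambda(\cdot\times C)$ for the countably many compact open sets $C\subseteq\cZ_s\setminus\{\emptyset\}$. The means are finite by (\ref{moments}). Using symmetry, we obtain
$$\Lambda=\sum_S\frac1{d!}\sum_{\pi\in\Sym(s)}\pi\big(\lambda_S\otimes\kappa(\mk(S))\big),$$
where $\kappa(\mk)$ is a locally finite measure on the nonempty types. Its mass is at most $1$ if $d=0$.

If $d>0$, choose a Borel map $h(\mk,\cdot):[0,\infty)\to\cZ_s$ that sends Lebesgue measure to $\kappa(\mk)/d!$ outside $\emptyset$. If $d=0$, choose $\phi(\mk,\cdot):[0,1]\to\cZ_s$ that sends it to $\kappa(\mk)$ outside $\emptyset$. Both maps can be taken jointly Borel. For each point $(t,x)$ of $\Pi_{S,d}$, give the tuple $(\tau(S),t)$ the type $h(\mk(S),x)$. If $d=0$, give $\tau(S)$ the type $\phi(\mk(S),U_S)$. Let $\widehat\Phi_r$ consist of those of these tuples that have nonempty type, and of their images under $\Sym(s)$. This process is local and equivariant. Given $\gamma_{r-1}$, it has independent increments on $\{t_1<\dots<t_s\}$ and intensity $\Lambda$.

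{\it The case $r=2s$.} Write $M=(M_v)_v$, where $v$ runs over the kernels of order $s$ in $\cD$. Permuting the kernels gives an action of $\Sym(s)$ with $M(\pi B)=\pi M(B)$. Linear combinations of kernels are kernels. So by Lemmas \ref{indep} and \ref{normal}, $\cL$ is Gaussian, with independent values on boxes of equal size and distinct supports. It is determined by the means $b(B)$ and the covariance matrices $Q(B)$ on boxes.

The entries of $Q$ are signed measures without atoms, and Lemma \ref{rigid} applies to them by (\ref{moments}). The coefficient of $\lambda_S$ in $Q$ is a positive semidefinite matrix depending on $\mk(S)$. It vanishes if $d=0$. By Cholesky factorization, write it as $d!\sum_lg_lg_l^{\top}$, with vectors $g_l=g_l(\mk(S))$ that are Borel functions of the mark. For $d>0$ put
$$L_S(B)=\sum_lg_l\,G_{S,d,l}\big(\{t:(\tau(S),t)\in B\}\big),$$
and define
$$\widehat\Phi_r(B)=b(B)+\sum_S\sum_{\pi\in\Sym(s)}\pi^{-1}L_S(\pi B).$$
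For a box $B$, the terms are independent centered Gaussian vectors given $\gamma_{r-1}$. Their covariances add up to $Q(B)$, since $Q$ is symmetric and each flat arises from $d!$ permutations. So the series converges in each coordinate. The field is additive, symmetric, local and equivariant, and it has the required independence. This proves (\ref{markov}).
\end{proof}

For the Removal Lemma we have to go back from types to nodes. Let $E$ be a set in which countably many tuples have nonempty types, and let $A\subseteq T$ have measure $1$. We treat $E$ and $A$ as disjoint. The {\bf lift} of $E$ is a random skeleton with sites in $E\cup A$. Tuples that meet $A$ are given the empty type. Level $s$ of the lift is built from the lower levels by the following independent choices.

\begin{itemize}
\item[(L1)] Let $Z\subseteq E$ be an $s$-set of nonempty type. Let $S$ consist of the nodes of lower level whose sites and ancestors' sites lie in $Z$. If $d=s-\|S\|>0$, create a node $(S,d,x)$ whose position $t$ is an ordering of the remaining elements of $Z$. Draw $(t,x)$ from the conditional law of a point of $\Pi_{S,d}$, given its unordered set of sites and the types that it produces. This law depends only on $\mk(S)$ and on the types of the orderings of $Z$.
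\item[(L2)] For each closed $S$ with $d=s-\|S\|>0$, add nodes from a Poisson process on $A^d\times\{x:h(\mk(S),x)=\emptyset\}$.
\item[(L3)] For each closed $S$ of weight $s$, draw $U_S$ uniformly. If $S$ has no node of level $s$, condition on $\phi(\mk(S),U_S)$ being the type of $\tau(S)$.
\end{itemize}

We fix Borel versions of these conditional laws that respect renaming of the elements. If the procedure produces two nodes with a common site or label, it fails. Otherwise we forget the sites and obtain the {\bf lifted shadow}. Its law does not depend on $A$.

\begin{lemma}[Lifting]\label{lift}
Let $|A|=1$. Given all the $\widehat\Phi_r$, the conditional law of $\zeta[A]$ is that of the lifted shadow of the typed tuples lying in $A$.
\end{lemma}

\begin{proof}
Given $\gamma_{2s-2}$ and $\widehat\Phi_{2s-1}$, Step $2s-1$ of the cascade is distributed as in (L1)--(L3), with $T$ in place of $A$. This is the disintegration of independent Poisson processes and uniform variables over their images. It uses only $\widehat\Phi_{2s-1}$ and the earlier skeleton.

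By (\ref{markov}), the statistics of rank above $r$ are conditionally independent of $\gamma_r$ given those of rank at most $r$. So the description remains valid if we condition on the earlier skeleton and on all the statistics. In particular, the sites created in (L2) almost surely occur in no tuple of nonempty type. Finally, the choices that concern nodes visible in $A$ use only tuples lying in $A$.
\end{proof}

\section{Applications to Hypergraphs of Unbounded Uniformity}

\subsection{Patterns and their densities}

A test hypergraph $K$ is a list of $k$-sets $e_1,\dots,e_m$. If $H$ is $k$-uniform, then $t(K,H)$ is the probability that a random map $V(K)\to V(H)$ sends every $e_j$ onto an edge. We write $\ti(K,H)$ for the same probability with a random injection. A nonempty set $J\subseteq[m]$ is a {\bf cell} of $K$ if some vertex lies in exactly those $e_j$ with $j\in J$. Its size is the number of such vertices.

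\begin{definition}
A {\bf pattern} is a list $K=(A_1,\dots,A_m)$ of Borel subsets of $T$ of measure $1$. Let $\alpha_J$ be the measure of the set of points lying in exactly those $A_j$ with $j\in J$. The cells of $K$ are the nonempty $J$ with $\alpha_J>0$. If the $K_i$ are $k_i$-uniform with $m$ edges and $k_i\to\infty$, we write $K_i\to K$ if each nonempty $J$ has size $(\alpha_J+o(1))k_i$ in $K_i$. A pattern or hypergraph is {\bf primitive} if the indicator vectors of its cells generate the group $\bZ^m$.
\end{definition}

\begin{definition}
An {\bf $\infty$-hypergraphon} is a measurable function $W:\Omega\to[0,1]$. The density of a pattern in $W$ is
$$t(K,W)=\bE\prod_{j=1}^mW(\gamma[A_j]).$$
\end{definition}

This density depends only on the numbers $\alpha_J$. By Lemma \ref{shadow}(i), it is continuous in them.

\subsection{The Counting Lemma}

Let $|X_i|=n_i$, $k_i\to\infty$ and $p_i=k_i/n_i\to0$. We often omit the index $i$, and limits in $i$ are taken along $\omega$. A function $f$ on the $k$-subsets of $X$ has orthogonal components $f^{=d}$ in the eigenspaces of the Johnson scheme. A uniformly bounded sequence of such functions is {\bf stable} if $\lim_{D\to\infty}\limo\sum_{d>D}\|f^{=d}\|^2=0$. It is {\bf sensitive} if $\limo\|f^{=d}\|=0$ for each $d\ge0$. Stable and sensitive sequences are asymptotically orthogonal.

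A random pair of sets is {\bf invariant} if its law is preserved by $\Sym(X)$.

\begin{lemma}\label{stable}
{\rm (i)} A sequence $f$ is stable if and only if for every $\e>0$ there is $\delta>0$ such that $\limo\bE(f(E)-f(E'))^2\le\e$ for all invariant pairs of $k$-sets with $|E\setminus E'|\le\delta k$.

{\rm (ii)} Let $f$ be sensitive and $c>0$. If $(E,E')$ is invariant and $|E\setminus E'|\ge ck$ with probability tending to $1$, then $\limo\bE f(E)f(E')=0$.

{\rm (iii)} If $0\le f\le1$, there is a stable $f^*$ such that $0\le f^*\le1$ and $f-f^*$ is sensitive.
\end{lemma}

\begin{proof}
Let $J_u$ average over the $k$-sets at distance $u$, and let $\theta_d(u)$ be its eigenvalues. Given $|E\setminus E'|=u$, the expectation of $f(E)f(E')$ is $\sum_d\theta_d(u)\|f^{=d}\|^2$. So (i) and (ii) follow from (\ref{johnson}) in the Appendix.

For (iii), work in the ultraproduct of the $L^2$ spaces, where the stable sequences lie in the closed span of the eigenspaces of fixed degree. By (\ref{johnson}), as $\delta\to0$ the functions $J_{\lfloor\delta k\rfloor}f$ converge to the projection of $f$ onto this span. They take values in $[0,1]$. So truncating a representative of the projection to $[0,1]$ does not change it.
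\end{proof}

Let $K$ be a primitive pattern. A {\bf gadget} is a set $P$ with $m$ vertices for each cell of $K$ and $m$ further {\bf spare} vertices. Let $Q_j\subseteq P$ consist of the vertices whose cell contains $j$.

\begin{lemma}\label{gadget}
Let $\sigma_j$ map the $|Q_j|$-subsets of $P$ into an abelian group. If $\sum_j\sigma_j(\beta Q_j)=0$ for all $\beta\in\Sym(P)$, then every $\sigma_j$ is constant.
\end{lemma}

\begin{proof}
We may assume that $m\ge2$. Take disjoint pairs $(a_1,b_1),\dots,(a_d,b_d)$ and a set $Z$ that contains every $a_l$ and no $b_l$. The corresponding $d$-th difference of $\sigma_j$ at $Z$ is the alternating sum of its values over the $2^d$ ways of replacing some of the $a_l$ by $b_l$.

Fix $j$. For each $j'\ne j$, some cell contains $j$ but not $j'$, because $A_j$ and $A_{j'}$ have equal measure and do not coincide almost everywhere. Given $Z$ and $m-1$ pairs, choose $\beta$ with $\beta Q_j=Z$ so that the $a_l$ are images of vertices of these cells and the $b_l$ are images of spare vertices. Take the alternating sum of the relation. The terms with $j'\ne j$ cancel, so all $(m-1)$-th differences of $\sigma_j$ vanish.

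Suppose that all $(d+1)$-th differences of all the $\sigma_j$ vanish, where $1\le d<m-1$. Fix $d$ pairs. The admissible sets $Z$ are connected by swaps of other elements, so the $d$-th difference $c_j$ of $\sigma_j$ does not depend on $Z$. Let all the $a_l$ come from one cell $J$ and all the $b_l$ from spare vertices. This gives $\sum_{j\in J}c_j=0$. By primitivity, every $c_j$ is zero. By descending induction, all first differences vanish.
\end{proof}

\begin{lemma}[Counting Lemma]\label{count}
Let $K_i\to K$, where $K$ is primitive, and let $y$ be a random injection of $V(K_i)$ into $X_i$. If $|f_1|,\dots,|f_m|\le1$ and one of these sequences is sensitive, then $\limo\bE\prod_jf_j(y(e_j))=0$.
\end{lemma}

\begin{proof}
Add $O(k)$ isolated vertices to $K_i$, to serve as spare vertices. Then $K_i$ contains $N\ge ck$ disjoint gadgets, where $c>0$ is fixed. Condition on $y$ outside the gadgets and on the image set of each gadget. The bijections from the gadgets to their images are then independent and uniform. Each $f_j(y(e_j))$ becomes a function of $N$ letters, namely the images of the sets $Q_j$. By Lemma \ref{gadget}, the joint law of the $m$ letters of one gadget has no abelian embedding.

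Suppose that $f_1$ is sensitive and that the limit has modulus greater than $2\e$. With probability at least $\e$, the conditional expectation has modulus at least $\e$. On this event, the inverse theorem in the Appendix shows that the conditional noise stability ${\rm Stab}_{1-\delta}(f_1)$ is at least $\delta$, where $\delta>0$ does not depend on $i$. Noise stability is never negative. Hence
$$\bE f_1(E)f_1(E')\ge\e\delta,$$
where $E=y(e_1)$ and $E'$ is obtained by resampling each letter with probability $\delta$. This pair is invariant. With probability tending to $1$, we have $|E\setminus E'|\ge\delta N/4$. This contradicts Lemma \ref{stable}(ii).
\end{proof}

\subsection{The Limit Object}

\begin{theorem}[Main Theorem]\label{main}
Let $H_i$ be $k_i$-uniform hypergraphs on $n_i$ vertices, where $k_i\to\infty$. There is an $\infty$-hypergraphon $W$ such that
$$\limo t(K_i,H_i)=t(K,W)$$
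whenever $K$ is a primitive pattern and $K_i\to K$. If $k_i/n_i\to0$, the same statement holds for $\ti$ in place of $t$.
\end{theorem}

\begin{proof}
Replace each vertex of $H_i$ by sufficiently many copies. The injective densities in this blow-up are within $1/i$ of the homomorphism densities in $H_i$, for all test hypergraphs with at most $i$ edges. So it suffices to prove the second statement.

Let $X_i=V(H_i)$ and $p_i=k_i/n_i$. Let $f$ be the indicator of the edge set, and take $f^*$ from Lemma \ref{stable}(iii). By the Counting Lemma, applied once for each edge,
\begin{equation}\label{replace}
\limo\ti(K_i,H_i)=\limo\bE\prod_jf^*(y(e_j)).
\end{equation}
For $Z\subseteq X$, let $g(Z)$ be the average of $f^*$ over the $k$-sets that contain $Z$ or are contained in $Z$. For $|A|=1$ put
$$V(A)=\{x:P_x(A)\ge1\},\qquad Y(A)=\limo g(V(A)).$$

Let $K=(A_1,\dots,A_m)$. With probability tending to $1$, only $o(k)$ vertices have two Poisson points in $\bigcup A_j$, and $(\alpha_J+o(1))k$ vertices have a point in the part belonging to $J$. So we can couple $y$ with the Poisson processes, invariantly under $\Sym(X)$, in such a way that $|y(e_j)\triangle V(A_j)|=o(k)$ in probability. By Lemma \ref{stable}(i) and Jensen's inequality, $f^*(y(e_j))-g(V(A_j))\to0$ in $L^2$. Thus the right side of (\ref{replace}) equals $\bE\prod_jY(A_j)$. The same lemma shows that
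\begin{equation}\label{cont}
\|Y(A)-Y(A')\|_2\to0\quad\mbox{as }|A\triangle A'|\to0.
\end{equation}

The set $V(A)$ contains each vertex independently with probability $p'=1-e^{-p}$. Consider the orthogonal expansion $g=\sum_dg_d$, where
$$g_d(Z)=\sum_{z\in X^{(d)}}v_d(z)\prod_{j=1}^d(1_{z_j\in Z}-p')$$
and $v_d$ is symmetric. Since $\|g_d\|\le1$, each $v_d$ with $d\geq1$ is a kernel. If $|A\setminus A'|=\delta$, the events $x\in V(A)$ and $x\in V(A')$ have correlation $\rho=1-\delta+o(1)$, and
$$\bE\big(g(V(A))-g(V(A'))\big)^2=2\sum_d(1-\rho^d)\|g_d\|^2.$$
So (\ref{cont}) gives $\lim_{D\to\infty}\limo\sum_{d>D}\|g_d\|^2=0$.

Let $A$ be elementary and let $d$ be fixed. Replacing each $1_{x\in V(A)}-p'$ by $\xi_x(A)$ changes $g_d(V(A))$ by $O(\sqrt p)$ in $L^2$. Next cut $A^d$ into cubes of side $2^{-N}$ and discard those that are not boxes. This changes it by $O(2^{-N/2})$. Therefore, in $L^2$,
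$$Y(A)=\limo g_0+\lim_{D\to\infty}\lim_{N\to\infty}\sum_{d=1}^D\ \sum_{B}M_{v_d}(B),$$
where $B$ runs over the boxes of side $2^{-N}$ in $A^d$.

Apply Theorem \ref{real} to the kernels $v_d$. The same formula now defines functions $\widehat Y(A)$ of $\gamma|A$. They are equivariant and have the same joint law as the $Y(A)$. By Lemma \ref{shadow}(ii), $\widehat Y([0,1))=W(\gamma[[0,1)])$ for some measurable $W:\Omega\to[0,1]$. By equivariance, $\widehat Y(A)=W(\gamma[A])$ for every elementary $A$ of measure $1$. So $\bE\prod_jY(A_j)=t(K,W)$ if the $A_j$ are elementary. By (\ref{cont}) and Lemma \ref{shadow}(i), this holds for all patterns.
\end{proof}

\noindent{\bf Remark:} The theorem of Elek and Szegedy for a fixed $k\geq2$ is also a case of Theorem \ref{real}. Take $X_i=V(H_i)$ and $p_i=1/|X_i|$. Then the vertex set and the set of ordered edges are rare. The vertices are realized by the nodes of level $1$ with labels in a set of measure $1$. Whether $k$ of them form an edge is decided by $\phi(\mk(S),U_S)$. After merging the label of each node $u$ with $U_{\{u\}}$, this is a symmetric function of $2^k-1$ independent variables.

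\begin{theorem}[Sharpness]\label{sharp}
{\rm (i)} Let $W$ be an $\infty$-hypergraphon and let $k_i\to\infty$. There are $k_i$-uniform hypergraphs $H_i$, on as many vertices as we wish, such that $t(K_i,H_i)$ and $\ti(K_i,H_i)$ tend to $t(K,W)$ whenever $K_i\to K$ and $K$ is primitive.

{\rm (ii)} If $K$ is not primitive, there are hypergraphs $H_i$ and sequences $K_i\to K$ and $K_i'\to K$ such that $t(K_i,H_i)$ and $t(K_i',H_i)$ have different limits. The same holds for $\ti$.
\end{theorem}

\begin{proof}
(i) Fix $k=k_i$ and sample $\gamma$. For a $k$-set $e\subseteq[n]$, let $A_e=\bigcup_{a\in e}[(a-1)/k,a/k)$. Make $e$ an edge of $H$ with probability $W(\gamma[A_e])$, independently for different $e$. Let $F$ be a $k$-uniform hypergraph with distinct edges. The expectation of $\ti(F,H)$ is the density in $W$ of the pattern $(A_e)_{e\in F}$. Its variance is $O_F(1/n)$, because vertex-disjoint copies are independent. So for large $n$, some outcome $H_i$ has both densities within $1/i$ of this expectation for all $F$ with at most $i$ edges. If $K$ is primitive, then $K_i$ eventually has distinct edges. The claim follows from the continuity of $t(\cdot,W)$.

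(ii) There is a prime $q$ modulo which the indicator vectors of the cells have rank $r<m$. Rational points are dense among the positive solutions of the equations $\sum_{J\ni j}\alpha_J=1$, where $J$ runs over the cells. So there are $K_i\to K$ with the same cells as $K$. Obtain $K_i'$ by replacing one vertex in each edge with a new vertex used by that edge only.

We adapt the parity construction of Frankl \cite{Fr}. Let $H_i$ consist of the $k_i$-subsets of $\bZ/q\times[k_i^3]$ whose first coordinates add up to zero. A random map from either test hypergraph is injective with probability tending to $1$. The edges impose linear systems of ranks $r$ and $m$ on the first coordinates. So the limits are $q^{-r}$ and $q^{-m}$.
\end{proof}

The condition $k_i/n_i\to0$ for injective densities cannot be dropped. If $k=n/3$, the $k$-sets containing a fixed vertex have density $1/3$, and no two are disjoint. But the density of two disjoint edges in any $W$ is $(\int W)^2$.

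\subsection{The Uniform Removal Lemma}

Let $k_i\to\infty$ and $k_i/n_i\to0$. Let $W$ and $\cD$ be as in the proof of the Main Theorem for injective densities. Let ${\bf H}$ be the ultraproduct of the edge sets, inside the ultraproduct of the sets $\binom{X_i}{k_i}$ with its Loeb measure. Each element of ${\bf H}$ is a subset of ${\bf X}$, so a list of them has cells.

\begin{lemma}[Infinite Removal Lemma]\label{infrem}
There is a nullset ${\bf I}$ with the following property. Let $K$ be a primitive pattern. If there are $E_1,\dots,E_m\in{\bf H}\setminus{\bf I}$ all of whose cells are cells of $K$, then $t(K,W)>0$.
\end{lemma}

\begin{proof}
{\it Good shadows.} Integrate $W$ over its normal variables. Let $\Sigma$ be the set of values of $\zeta[A]$ for which the result is positive. Consider windows without their sites, and let $\Sigma_L$ be the set of $L$-windows given which $\Sigma$ has conditional probability greater than $1-1/m$.

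The windows of a given combinatorial shape are parametrized by their labels and their variables $U_S$. The law of these parameters is equivalent to Lebesgue measure on a product of intervals. Call a value of $\zeta[A]$ {\bf good} if, for all large integers $L$, its $L$-window is a density point of $\Sigma_L$. By martingale convergence and the Lebesgue density theorem, almost every element of $\Sigma$ is good.

{\it The nullset.} Enumerate the rare sets of $\cD$ as $R_1,R_2,\dots$. For $E\subseteq{\bf X}$, let $\tr_l(E)$ be the isomorphism class of the structure formed by the tuples of $R_1,\dots,R_l$ inside $E$. Suppose that all these structures are finite. Then, by K\"onig's lemma, the sequence $\tr(E)=(\tr_l(E))_l$ determines the typed tuples of $E$ up to isomorphism. So the law of the lifted shadow of $E$ is a Borel function of $\tr(E)$. Call $\tr(E)$ good if its terms are finite and the lift almost surely succeeds and has a good shadow. Let ${\bf I}$ consist of the $E\in{\bf H}$ for which $\tr(E)$ is not good.

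Consider an invariant pair of sets that have size at most $2k$ and differ in at most $\delta k$ elements. The expected number of tuples of a rare set that lie in just one of them is $O(\delta)$. This has two consequences. First, the indicator of each finite value of $\tr_l$ is stable, by Lemma \ref{stable}(i). So $\limo(f-f^*)$ is orthogonal to all bounded Borel functions of $\tr$. Second, for a uniform $k$-set $E$, the pair $(\limo f^*(E),\tr(E))$ has the same law as $(Y(A),\tr(V(A)))$, where $A=[0,1)$.

It follows that the measure of ${\bf I}$ is the expectation of $\widehat Y(A)$ over the event that the typed tuples lying in $A$ have a trace that is not good. Almost surely $\zeta[A]$ is good where $\widehat Y(A)=W(\gamma[A])$ is positive. Also, $\widehat Y(A)$ is a function of the $\widehat\Phi_r$. So this expectation is zero by Lemma \ref{lift}.

{\it Simultaneous lifting.} Let $K=(A_1,\dots,A_m)$ and $E_1,\dots,E_m$ be as in the statement. Lift each $E_j$, using $A_j$ in (L2), and couple the lifts as follows. Make the same choice whenever the same set $Z$ occurs in (L1) or the same closed set occurs in (L3). In (L2), restrict one Poisson process on $T^d\times[0,\infty)$ to each $A_j^d$. Nodes with different sites count as different.

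By induction on the level, this coupling is well defined, and a node of one lift belongs to the $j$-th lift exactly if its sites and its ancestors' sites lie in $E_j\cup A_j$. Assign to each site the set of those $j$ for which it lies in $E_j\cup A_j$. Almost surely each of these sets is a cell of $K$, and all $m$ lifted shadows are good. Fix such an outcome. Choose $L$ so that all $m$ of the $L$-windows are density points of $\Sigma_L$.

The union of these windows is a finite closed set $\mathcal U$ of nodes. We keep its shape and the cells assigned to its sites, and regard the sites of different nodes as different. We let the labels and all the $U_S$, $S\subseteq\mathcal U$, vary as independent coordinates. The condition that the $j$-th window lies in $\Sigma_L$ defines a cylinder in this parameter space. The $m$ cylinders have a common density point, so their intersection has positive measure.

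Now take a true cascade. With positive probability, its $L$-window over $\bigcup A_j$ has the shape of $\mathcal U$, has its sites in the assigned cells, and has its parameters in this intersection. Condition on such a window and on its sites. Everything outside the window is still generated independently. So each event $\zeta[A_j]\in\Sigma$ has conditional probability greater than $1-1/m$. Hence all $m$ of these events hold together with positive probability.

{\it The normal variables.} Condition on a skeleton for which they all hold. The functions $1_{A_j}$ are linearly independent, so their Gram matrix is at least $c\,{\rm Id}$ for some $0<c<1$. The covariance matrix of $(G_{S,d,l}(A_j^d))_{j\le m}$ is its $d$-th entrywise power. By the Schur product theorem, this is also at least $c\,{\rm Id}$.

So the normal variables of $\gamma[A_j]$ can be written as $\sqrt{1-c}\,Z_j+\sqrt c\,N_j$. Here each $Z_j$ and each $N_j$ is a standard normal sequence, and the $N_j$ are independent of each other and of $(Z_1,\dots,Z_m)$. Integrating $W(\gamma[A_j])$ over $N_j$ gives an almost surely positive function of $Z_j$ (see the Appendix). Therefore $t(K,W)>0$.
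\end{proof}

\begin{theorem}[Uniform Removal Lemma]\label{removal}
For every $m$ and all $\alpha,\e>0$ there are $\delta>0$ and $C$ such that the following holds for every $k$. Let $K$ be a primitive $k$-uniform hypergraph with $m$ edges, all of whose cells have size at least $\alpha k$. Let $H$ be a $k$-uniform hypergraph on $n\ge Ck$ vertices with $\ti(K,H)<\delta$. Then all copies of $K$ in $H$ can be destroyed by deleting at most $\e\binom nk$ edges.
\end{theorem}

\begin{proof}
Otherwise there are counterexamples $K_i,H_i$ with $\ti(K_i,H_i)\to0$ and $k_i/n_i\to0$. If $k_i$ is bounded along a subsequence, this contradicts the ordinary Hypergraph Removal Lemma (see \cite{ES1}). So we may assume that $k_i\to\infty$, that all the $K_i$ have the same cells, and that $K_i\to K$. The pattern $K$ has these cells too, so it is primitive. By the Main Theorem, $t(K,W)=0$.

Cover ${\bf I}$ by an ultraproduct of sets $I_i$ that has measure less than $\e$. For $\omega$-almost all $i$ we have $|I_i|\le\e\binom{n_i}{k_i}$, so $H_i\setminus I_i$ contains a copy of $K_i$. The ultraproducts of the edges of these copies contradict Lemma \ref{infrem}.
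\end{proof}

Let ${\rm ex}(n,K)$ be the largest number of edges in a hypergraph on $n$ vertices that contains no copy of $K$.

\begin{corollary}
Let $K$ be a primitive pattern, and let $K_i\to K$ have the same cells as $K$. Whenever $n_i/k_i\to\infty$,
$$\lim_{i\to\infty}{\rm ex}(n_i,K_i)\Big/\binom{n_i}{k_i}=\max\Big\{\int_\Omega W\ :\ t(K,W)=0\Big\}.$$
\end{corollary}

\begin{proof}
Apply the Main Theorem to extremal hypergraphs. A single edge is primitive, so every ultralimit of the left side equals $\int W$ for some $W$ with $t(K,W)=0$. Conversely, given such a $W$, take $H_i$ from Theorem \ref{sharp}(i) on at least $n_i$ vertices. By Theorem \ref{removal}, we can make $H_i$ free of $K_i$ while changing its edge density by $o(1)$. Then pass to a densest induced subhypergraph on $n_i$ vertices.
\end{proof}

The maximum can be positive. Let $m=5$, and let the cells be all the sets of size $3$ or $4$. Such a pattern is primitive, and $[5]$ cannot be partitioned into cells. So the $k$-sets that meet a fixed set of $\lfloor n/k\rfloor$ vertices exactly once contain no $K_i$. Their density tends to $1/e$.

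\section{Appendix on the quoted results}

\noindent\underline{Loeb measure} \cite{Ke}: The ultraproduct of probability spaces carries a complete probability measure. Integration commutes with uniformly bounded ultralimits, and $\bE\limo Z_i\le\limo\bE Z_i$ if $Z_i\ge0$. A nullset is contained in ultraproduct sets of arbitrarily small measure. On the ultraproduct of products of two spaces, Fubini's theorem holds: almost all sections of an integrable function are integrable, and its integral equals the iterated integral.

\medskip
\noindent\underline{Point processes} \cite[Chapter 12]{Ka1}: A Poisson process $\Pi$ of intensity $\nu$ satisfies the Mecke formula
$$\bE\sum_{z\in\Pi}F(\Pi,z)=\int\bE F(\Pi+\delta_z,z)\,\nu(dz).$$
Consider a marked point process with at most one point at each position, with independent restrictions to disjoint sets of positions, and with $\sigma$-finite intensity $\Lambda$. At the positions $t$ with $\Lambda(\{t\}\times\cdot)\ne0$, it has independent points, whose marks have these subprobability laws. Elsewhere it is an independent Poisson process. In particular, $\Lambda$ determines its law.

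\medskip
\noindent\underline{Normal laws:} Suppose that, for each $N$, a given law is a translate of the law of a sum of independent variables, and that the largest modulus of these variables tends to zero in probability as $N\to\infty$. Then the law is normal, possibly degenerate \cite{GK}.

Let $Z$ and $N$ be independent sequences of independent standard normal variables, and let $0<c<1$. If $F\ge0$ is bounded and $\bE F(Z)>0$, then $\bE(F(\sqrt{1-c}\,Z+\sqrt c\,N)\mid Z)>0$ almost surely \cite{Bo}.

\medskip
\noindent\underline{The Johnson scheme} \cite{GM}: For $n\ge2k$, the functions on the $k$-subsets of an $n$-set split into orthogonal spaces indexed by $0\le d\le k$. Every operator that commutes with the symmetric group is scalar on each of them. Consider the operator that deletes $u$ random elements and then adds $u$ random elements, possibly deleted ones. In terms of falling factorials, its eigenvalues are
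$$\frac{(k-u)_d\,(n-k)_d}{(k)_d\,(n-k+u)_d}.$$
For $J_u$, the deleted and added sets are disjoint instead of independent. The nontrivial normalized eigenvalues of the Kneser graph on the $u$-subsets of an $(n-k+u)$-set have modulus at most $u/(n-k)$. So the two operators differ by at most $k/(n-k)$ in norm. If $k\to\infty$ and $k/n\to0$, it follows that
\begin{equation}\label{johnson}
\theta_d(u)=(1-u/k)^d+o(1)\ \mbox{ for fixed }d,\qquad|\theta_d(u)|\le(1-u/k)^d+o(1).
\end{equation}
Both estimates are uniform in $u$, and the second is also uniform in $d$.

\medskip
\noindent\underline{The inverse theorem} \cite[Theorem 1]{BKLM}: Let $\mu$ be a distribution on a finite product $\Sigma_1\times\dots\times\Sigma_m$. An {\bf abelian embedding} consists of maps $\sigma_j$ from the $\Sigma_j$ into an abelian group, not all constant, such that $\sum_j\sigma_j(a_j)=0$ on the support of $\mu$. Suppose that there is none. Then for every $\e>0$ there is $\delta>0$ such that the following holds for all large $N$. If $f_j:\Sigma_j^N\to[-1,1]$ and $|\bE_{\mu^{\otimes N}}\prod_jf_j|\ge\e$, then ${\rm Stab}_{1-\delta}(f_j)\ge\delta$ for each $j$. Here ${\rm Stab}_{1-\delta}(f)=\bE f(a)f(a')$, where $a'$ is obtained from $a$ by resampling each letter independently with probability $\delta$.

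\end{document}
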